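\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\mH}{\mathbb{H}}
\newcommand{\mM}{\mathbb{M}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Qr}{Q^{\mathrm{rad}}}
\newcommand{\La}{\Lambda}
\newcommand{\sLa}{\Lambda^*}
\newcommand{\wLa}{\widetilde{\Lambda}}
\newcommand{\Las}{\Lambda^{\mathrm{spin}}}
\newcommand{\sLas}{\Lambda^{\mathrm{spin},*}}
\newcommand{\wLas}{\widetilde{\Lambda}^{\mathrm{spin}}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Exact values and lower bounds for the threshold constants of Yamabe type bordism invariants}
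\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under a $k$-dimensional surgery the Yamabe invariant of a closed $m$-manifold is monotone below a threshold $\Lambda_{m,k}$. Ammann and Gro\ss e compared this threshold with its variational and spinorial versions. We determine it in terms of a Gagliardo--Nirenberg constant, in all dimensions if $k\le 3$ and in all sufficiently large dimensions for every other $k$. In these cases, which include all $m\le 6$, this proves two conjectures of Ammann, Dahl and Humbert. For all $k\le m-3$ we show that the variational constant is a threshold and that it exceeds $0.86$ times the Yamabe invariant of the sphere. We also give an explicit lower bound for the spinorial threshold in codimension two. As an application, the Fubini--Study metric does not attain the Yamabe invariant of $\CP^3$.
\end{abstract}

\maketitle

\section{Introduction}

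Let $M$ be a closed manifold of dimension $m\ge 3$, and let $Q^*(M,g)$ be the Yamabe constant of the conformal class of $g$. Maximizing over all metrics gives the smooth Yamabe invariant
\[\sigma^*(M):=\sup_g Q^*(M,g)\le Q^*(\mS^m).\]
One of the few general tools for bounding it from below is the surgery formula of Ammann, Dahl and Humbert \cite{ADH}. If $M'$ arises from $M$ by a surgery of dimension $k\le m-3$, then
\begin{equation}\label{surg}
\sigma^*(M')\ge\min\{\sigma^*(M),\La_{m,k}\}.
\end{equation}
The threshold $\La_{m,k}>0$ is defined through solutions of the Yamabe equation on the spaces $\mM_c^{m,k}=\mH_c^{k+1}\times\mS^{m-k-1}$, $c\in[0,1]$, where $\mH_c^{k+1}$ has curvature $-c^2$. A parallel formula for the Dirac operator holds for $k\le m-2$, with a threshold $\Las_{m,k}$ \cite{ADHspin}.

Ammann and Gro\ss e \cite{AG} proved that $\Las_{m,k}\ge\La_{m,k}=\inf_cQ^*(\mM_c^{m,k})$ if $k\le m-4$ or $k=m-3\le 3$. This leaves the problem of finding the infimum. Two conjectures in \cite[Sec.~3]{ADH} predict the answer:
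\begin{itemize}
\item[(I)] The function $c\mapsto Q^*(\mM_c^{m,k})$ is minimal at $c=0$.
\item[(II)] Test functions that are constant on the sphere factor suffice to compute $Q^*(\mM_c^{m,k})$.
\end{itemize}
For $c=0$, statement (II) is the round case of a question of Akutagawa, Florit and Petean \cite{AFP}. They expressed the infimum over such test functions by a Gagliardo--Nirenberg constant. Henry and Petean \cite{HP} studied this restricted infimum for $c>0$. In three cases they checked numerically that it satisfies (I) up to one percent. For the thresholds themselves, as far as we know, only estimates were available when $k\ge1$, see \cite{ADHprod,ADHsq,ADHlow,AG,PR,RV}.

We prove (I) and (II) for $k\le3$ in all dimensions, and for each larger $k$ in all but finitely many dimensions. The main tool is a variant of Obata's argument \cite{Ob}. Arguments of this type give symmetry results on manifolds of positive Ricci curvature \cite{BV} and on cylinders \cite{DEL}. In our situation the symmetric solution is not explicit, and the Ricci term in Obata's identity has no sign. We correct this term by a second divergence, built from the Ricci curvature of the symmetric solution.

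We also treat the two codimensions in which the results of \cite{AG} are incomplete. In codimension three we show that \eqref{surg} holds with the variational constant in every dimension. In codimension two we give an explicit positive lower bound for the spinorial threshold.

The article is organized as follows. Section~\ref{sec_prelim} fixes notation and recalls known facts, and Section~\ref{sec_results} states the results. Sections~\ref{sec_rad} and~\ref{sec_est} study the symmetric solution. The conjectures are proved, in the range stated above, in Sections~\ref{sec_obata} and~\ref{sec_sym}. The remaining sections contain the surgery formula, the explicit bounds and the applications.

\section{Preliminaries}\label{sec_prelim}

\subsection{Notations}
We set $a=a_m=4\frac{m-1}{m-2}$, $p=\frac{2m}{m-2}$, $q=\frac{2m}{m-1}$ and $q^*=\frac{2m}{m+1}$. The unit sphere $\mS^m$ has metric $\sigma^m$ and volume $\omega_m$, so that $Q^*(\mS^m)=m(m-1)\omega_m^{2/m}$. The Laplacian $\Delta$ is nonnegative, $L=a\Delta+\scal$, and
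\[\cE(u)=\int \big(a|du|^2+\scal\,u^2\big).\]
We abbreviate
\[n=m-k-1,\qquad l=n-1,\qquad N=m-2=k+l,\qquad \kappa=\frac{k}{m-1}.\]

\subsection{The model spaces}
In polar coordinates the metric of $\mM_c^{m,k}$ is $dr^2+f(r)^2\sigma^k+\sigma^n$. Here $f=c^{-1}\sinh(cr)$ for $c>0$ and $f=r$ for $c=0$. A function is \emph{radial} if it depends only on $r$. It is \emph{invariant} if it depends only on $r$ and on the point of $\mS^n$.

In horospherical coordinates the metric is $d\tau^2+\exp(2c\tau)g_{\mR^k}+\sigma^n$. Hence $\mM_c^{m,k}$ is conformal to
\begin{equation}\label{cone}
\mR^k\times C_c,\qquad C_c:=\big(\mR\times\mS^n,\ \exp(-2c\tau)(d\tau^2+\sigma^n)\big).
\end{equation}
The factor $C_c$ is a cone for $c>0$ and a cylinder for $c=0$. Its scalar curvature is $nl(1-c^2)\exp(2c\tau)\ge0$.

Let $k\le m-3$. The space $\mM_c^{m,k}$ has $\scal=nl-c^2k(k+1)$. We define $\mu>0$ by
\[\mu^2=\frac{4\,\scal}{a}+c^2k^2=(1-c^2)\frac{Nnl}{m-1}+c^2l^2,\qquad\text{so that}\qquad 1\le l\le\mu\le l+\tfrac12 .\]
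The spectrum of $\Delta$ on $\mH^{k+1}_c$ starts at $c^2k^2/4$, so $\cE(u)\ge\frac a4\mu^2\|u\|_2^2$. Therefore $\cE$ is equivalent to the square of the $H^1$-norm, uniformly in $c$.

\subsection{Yamabe type constants and thresholds}
We follow the notation of \cite{AG}. For a Riemannian manifold $M$, assumed to be spin in the second formula, set
\[Q^*(M)=\inf\frac{\cE(u)}{\|u\|_p^2},\qquad
Q^*_{\rm spin}(M)=4\frac{m-1}{m}\Big(\inf_{(D\varphi,\varphi)>0}\frac{\|D\varphi\|_{q^*}^2}{(D\varphi,\varphi)}\Big)^2 .\]
The test functions and test spinors are smooth and compactly supported. The circle always carries the bounding spin structure. The constant $\widetilde Q(M)$ is the infimum of all $\lambda$ for which $Lu=\lambda u^{p-1}$ has a nonnegative solution in $C^2\cap L^2\cap L^\infty$ with $\|u\|_p=1$. It has a spinorial analogue $\widetilde Q_{\rm spin}$, see \cite[Sec.~2.5]{AG}.

Evaluating these four constants on $\mM_c^{m,k}$ and taking the infimum over $c\in[0,1]$ gives $\sLa_{m,k}$, $\sLas_{m,k}$, $\wLa_{m,k}$ and $\wLas_{m,k}$. The last one is the spinorial threshold $\Las_{m,k}$.

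\begin{theorem}[{\cite[Thm.~3.1 and Secs.~5--7, 9]{AG}}]\label{known}\
\begin{itemize}
\item[(i)] For $k\le m-2$ one has $\sLas_{m,k}=\wLas_{m,k}=\Las_{m,k}\ge\sLa_{m,k}$ and $\wLa_{m,k}\ge \sLa_{m,k}$.
\item[(ii)] If $k\le m-4$ or $k=m-3\le3$, then $\sLa_{m,k}=\wLa_{m,k}=\La_{m,k}$.
\item[(iii)] For $k\le m-3$ one has $Q^*(\mM_1^{m,k})=\widetilde Q(\mM_1^{m,k})=Q^*(\mS^m)$.
\end{itemize}
\end{theorem}

For $k=0$ the model space does not depend on $c$, so $\sLa_{m,0}=\wLa_{m,0}=Q^*(\mS^m)$.

For $1\le k\le m-3$ let $\Qr_c$ be the infimum of $\cE(u)/\|u\|_p^2$ over the functions on $\mM_c^{m,k}$ that are constant on $\mS^n$. This is a subcritical problem, and it has a smooth, positive, radial, nonincreasing minimizer. Moreover, $\Qr_c$ is continuous on $[0,1]$ and $\Qr_1=Q^*(\mS^m)$. For these facts see \cite{AFP} and \cite[Thm.~1.2, Prop.~1.3, Sec.~4]{HP}. By \cite[Thm.~1.4]{AFP},
\begin{equation}\label{GN}
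\Qr_0=G_{m,k}:=m\Big(\frac{a}{k+1}\Big)^{\frac{k+1}m}l^{\frac nm}\,\omega_n^{\frac2m}
\inf_{0\ne v\in H^1(\mR^{k+1})}\frac{\|dv\|_2^{2(k+1)/m}\,\|v\|_2^{2n/m}}{\|v\|_p^2}.
\end{equation}

\section{Overview of the results}\label{sec_results}

The main theorem evaluates the constants in Theorem~\ref{known}(ii).

\begin{theorem}\label{main}
For every $k\ge1$ there is an integer $m_0(k)\geq k+3$, equal to $k+3$ if $k\le3$, with the following property. For $m\ge m_0(k)$ and $c\in[0,1]$ we have $Q^*(\mM_c^{m,k})=\Qr_c$, and this number is strictly increasing in $c$. Consequently
\[\sLas_{m,k}=\wLas_{m,k}=\Las_{m,k}\ \ge\ \sLa_{m,k}=\wLa_{m,k}=\La_{m,k}=Q^*(\mR^{k+1}\times\mS^{m-k-1})=G_{m,k}.\]
\end{theorem}

This determines all $\La_{m,k}$ with $m\le6$. The numerical values of $G_{m,k}$ in \cite{AFP} give
\[\La_{4,1}\approx59.40,\quad\La_{5,1}\approx78.19,\quad\La_{5,2}\approx75.40,\quad\La_{6,1}\approx95.87,\quad\La_{6,2}\approx94.71,\quad\La_{6,3}\approx91.68.\]
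These approximations are not used in any proof.

For $k\ge4$ our $m_0(k)$ is not explicit, and the conjectures remain open for $k+3\le m<m_0(k)$. However, $\Qr_c$ is strictly increasing in those cases too (Proposition~\ref{mono}), so (II) always implies (I). The next two theorems hold for all $k\le m-3$.

\begin{theorem}\label{thm_surg}
For all $0\le k\le m-3$ we have
\[\sLas_{m,k}=\wLas_{m,k}=\Las_{m,k}\ge\sLa_{m,k}=\wLa_{m,k}.\]
If $M'$ arises from a closed manifold $M^m$ by a $k$-dimensional surgery, then $\sigma^*(M')\ge\min\{\sigma^*(M),\sLa_{m,k}\}$.
\end{theorem}

The new case is $k=m-3\ge4$. We do not claim that the constant $\La_{m,m-3}$ defined in \cite{ADH} equals $\sLa_{m,m-3}$. The theorem says that it can be replaced by $\sLa_{m,m-3}$ in \eqref{surg}.

\begin{theorem}\label{thm_bound}
Let $0\le k\le m-3$. Put $\ep_j=j$ for $j\le3$ and $\ep_j=l+j+1$ for $j\ge4$. Then
\[\frac{\sLa_{m,k}}{Q^*(\mS^m)}\ \ge\ \prod_{j=1}^k\Big(1-\frac1{(l+j)^2}\Big)^{\ep_j/m}\ >\ \max\{0.86,\ m^{-1/m}\}.\]
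\end{theorem}

In codimension two $\sLa_{m,m-2}=0$ by \cite[Sec.~9]{AG}, so Theorem~\ref{known}(i) gives no positive bound. A different argument yields the following.

\begin{theorem}\label{thm_spin}
For $m\ge3$ we have $\Las_{m,m-2}\ge5^{-1/m}\big(1-\frac1m\big)^2\,Q^*(\mS^m)$.
\end{theorem}

Table~\ref{tab} lists some values. For $k\le m-4$ and large $m$, the bound from \cite{ADHprod,ADHsq} can be better than Theorem~\ref{thm_bound}.

\begin{table}[h]
\centering
\begin{tabular}{l||c|c|c|c|c|c|c}
$m$&4&5&6&7&8&9&10\\ \hline
$Q^*(\mS^m)$&61.6&79.0&96.3&113.5&130.7&147.9&165.0\\ \hline
$\sLa_{m,m-3}\ge$, by \cite{RV,ADHlow,AG}&43.9&49&50.0&65.2&78.7&91.8&104.9\\ \hline
$\min_{k\le m-3}\sLa_{m,k}>$, by Theorem~\ref{thm_bound}&57.2&71.1&85.4&98.9&113.0&127.6&142.5\\ \hline
$\Las_{m,m-2}>$, by Theorem~\ref{thm_spin}&23.1&36.6&51.1&66.2&81.8&97.7&113.7
\end{tabular}
\\[1mm]
\caption{Earlier and new lower bounds.}\label{tab}
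\end{table}

\begin{corollary}\label{cor}\
\begin{itemize}
\item[(i)] $\sigma^*(S^2\times S^2)>57.2>\sigma^*(\CP^2)$.
\item[(ii)] Let $M$ be a closed simply connected spin manifold of dimension $m\ge5$ that is a spin boundary. Then $\sigma^*(M)>0.86\,\sigma^*(S^m)$. For $m=5,6,7$ the boundary condition holds automatically.
\item[(iii)] $\sigma^*(\CP^3)>85.4$. In particular, the Fubini--Study metric does not attain $\sigma^*(\CP^3)$.
\end{itemize}
\end{corollary}

The last conclusion was pointed out in \cite[Sec.~1]{AG} as a consequence of the conjectures.

\section{Radial minimizers}\label{sec_rad}

In Sections~\ref{sec_rad}--\ref{sec_sym} we assume $1\le k\le m-3$ and, unless stated otherwise, $0\le c<1$. A \emph{solution} is a smooth, positive, invariant function $u\in H^1(\mM_c^{m,k})$ with $Lu=u^{p-1}$. We fix a radial nonincreasing minimizer $u_0$ for $\Qr_c$, scaled to be a solution, and set
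\[\phi_0=u_0^{-2/N},\qquad P=\frac{\phi_0'}{\phi_0}\ge0,\qquad \alpha=\frac{f'}f,\qquad P_\infty=\frac{ck+\mu}{N}\le\frac54 .\]

\subsection{Behaviour at infinity}

\begin{lemma}\label{decay}
As $r\to\infty$ we have $P\to P_\infty$ and $P'\to0$. Let $u$ be any solution, $\phi=u^{-2/N}$ and $\psi=\log(\phi/\phi_0)$. Then $\psi=o(r)$, and there is $\nu>\max\{0,P_\infty-\mu/2\}$ with $|\nabla\psi|+|\nabla^2\psi|=O(\exp(-\nu r))$.
\end{lemma}

\begin{proof}
The $H^1$-norm of $u$ on unit balls tends to zero at infinity, so $u\to0$ by local regularity. Hence $L-u^{p-2}$ is coercive on $\{r>r_1\}$ for large $r_1$. For small $\ep>0$ the functions $\exp(-(\frac{ck+\mu}2\mp\ep)r)$ lie in $H^1$. For large $r$ they are a supersolution and a subsolution of this operator. The maximum principle gives $\log\phi=P_\infty r+o(r)$, and the same holds for $\phi_0$. By Harnack's inequality and interior estimates, $|\nabla\log u|$ and $P$ are bounded.

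The equation for $u_0$ reads $P'=\frac N2P^2-ckP-\frac{2\,\scal}{aN}+o(1)$. So the bounded function $P$ converges to a root of this quadratic polynomial, and the root must be $P_\infty$.

Since $P_\infty^2<2\le n$, we can choose $\nu_1$ with
\[\max\{0,P_\infty-\mu/2\}<\nu_1<2P_\infty,\qquad \nu_1(\nu_1+\mu)<n.\]
The quotient $U=u/u_0=\exp(o(r))$ satisfies
\[\partial_r^2U+b\,\partial_rU-\Delta^{\mS^n}U=a^{-1}(u_0^{p-2}-u^{p-2})U,\qquad b=k\alpha-NP\to-\mu .\]
The right-hand side and its gradient are $O(\exp(-\nu_1r))$.

Let $\bar U(r)$ be the mean of $U$ over $\mS^n$. Integrating the averaged equation gives $\bar U'=C\exp(-\int b)+O(\exp(-\nu_1r))$. Here $C=0$, because $U$ grows subexponentially. So $\bar U'$ and $\bar U''$ are $O(\exp(-\nu_1r))$.

The first positive eigenvalue of $\mS^n$ is $n$. Hence $v(r)=\|U-\bar U\|_{L^2(\mS^n)}$ satisfies $v''+bv'-nv\ge-C\exp(-\nu_1r)$ wherever $v>0$. Comparing with $C'\exp(-\nu_1r)+\ep\exp(\mu r)$ and letting $\ep\to0$ gives $v=O(\exp(-\nu_1r))$. Interior estimates on $\mR\times\mS^n$ now yield $|\nabla U|+|\nabla^2U|=O(\exp(-\nu_1r))$. The claim follows with any $\nu$ slightly smaller than $\nu_1$.
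\end{proof}

\subsection{The trace-free Ricci tensor}
Let $\gamma=(l+kc^2)/N$. For a solution $u=\phi^{-N/2}$ let $E$ be the trace-free part of $\phi^{-1}\nabla^2\phi+\gamma\sigma^n$. Then $NE$ is the trace-free Ricci tensor of the model metric multiplied by $\phi^{-2}$. That metric has constant scalar curvature, so the Bianchi identity gives
\begin{equation}\label{bianchi}
\Div(\phi^{-N}E)=0.
\end{equation}
Here and below, all derivatives and norms refer to the model metric.

Let $E_0$ be this tensor for $u_0$, and set
\[t=P'+P^2-\alpha P,\qquad y=\alpha P-c^2,\qquad K=n\kappa(\gamma-c^2)=\frac{n\kappa l(1-c^2)}{N}>0 .\]
We write $e$ for the eigenvalue of $E_0$ on $\partial_r$ and $e_S$ for its eigenvalue on $T\mS^n$. The remaining eigenvalue is $e-t$. From the definition of $E_0$,
\begin{equation}\label{alg}
n\kappa y=K+m\kappa e-kt,\qquad ne_S=kt-(k+1)e .
\end{equation}
The functions $e,t,y$ are smooth and bounded on $[0,\infty)$, and $t(0)=0$.

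A dot denotes the derivative $\alpha^{-1}\partial_r$. We also use
\[s=(f')^{-2},\qquad x=1-s=\frac{c^2}{\alpha^2},\qquad w=\frac P\alpha,\qquad z=\frac y{\alpha^2}=w-x .\]
Direct differentiation gives
\begin{equation}\label{ode0}
\dot\alpha=-s\alpha,\qquad\dot x=2xs,\qquad\dot w=w(1+s-w)+\frac t{\alpha^2},\qquad\dot y=t-wy .
\end{equation}
Moreover,
\begin{equation}\label{ode}
\dot e=Nwe-kt,\qquad\dot t=-(k+1+w)t+w\Big(me+\frac Kk\Big).
\end{equation}
The first of these equations is \eqref{bianchi}. The second follows by differentiating the first identity in \eqref{alg}.

\begin{lemma}\label{maxpr}
Let $A,T\in C^1(0,\infty)$ with $A$ bounded, and let $\theta\ge0$ be continuous. Suppose that
\[\dot A=NwA-kT,\qquad\dot T\ge-(k+1+w+\theta)T+mwA .\]
Then $A\ge0$.
\end{lemma}

\begin{proof}
With $B=mA-(m-1)T$ the hypotheses become
\[\dot A=(Nw-m\kappa)A+\kappa B,\qquad\dot B\le-(w+1-\kappa+\theta)B+m(1-\kappa+\theta)A .\]
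So once $A$ and $B$ are both negative, they stay negative. The derivative of $\hat A=f^{m\kappa}\phi_0^{-N}A$ has the sign of $B$. The function $\hat A$ tends to zero at $r=0$. It also tends to zero at infinity, since $cm\kappa=ck+c\kappa<NP_\infty$.

If $A$ were negative somewhere, there would be a point with $\hat A<0$ and $\hat A'<0$. From that point on $\hat A$ would decrease, which is impossible.
\end{proof}

\begin{lemma}\label{pos}
For $r>0$ the functions $e,t,y,w$ are positive, and $kt\le K+(k-l)e$.
\end{lemma}

\begin{proof}
Lemma~\ref{maxpr} and \eqref{ode} give $e\ge0$. Then $f^{k+1}\phi_0t$ is nondecreasing by \eqref{ode}, so $t\ge0$. By \eqref{ode0}, $\phi_0y$ is nondecreasing, and $y(0)>0$ by \eqref{alg}. Thus $y>0$, then $w>0$, and then $t>0$. So $\phi_0^{-N}e$ is strictly decreasing, which forces $e>0$.

Now put $A=ky-Ne$ and $T=(m-1)(wy-t)$. Equations \eqref{alg}--\eqref{ode} give
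\[\dot A=NwA-kT,\qquad\dot T=-(k+1+w+z)T+mwA+2(m-1)swy .\]
Hence $ky\ge Ne$ by Lemma~\ref{maxpr}. Insert this into \eqref{alg} and use $mk-Nn=(m-1)(k-l)$.
\end{proof}

\begin{proposition}\label{mono}
For all $1\le k\le m-3$ the function $c\mapsto\Qr_c$ is strictly increasing on $[0,1]$.
\end{proposition}

\begin{proof}
Let $0<c<1$. The product of $\mH_c^{k+1}$ with the $n$-sphere of radius $\lambda$ is homothetic to $\mM_{\lambda c}^{m,k}$. On this product $u_0$ has the Yamabe quotient
\[F(\lambda)=\lambda^{2n/m}\|u_0\|_p^{-2}\int\big((m-1)NP^2+nl\lambda^{-2}-c^2k(k+1)\big)u_0^2 ,\]
where the norm and the integral are taken on $\mM_c^{m,k}$. We have $me_S=(k+1)\gamma-(P'+P^2+k\alpha P)$ and $\int(P'+k\alpha P)u_0^2=N\int P^2u_0^2$. Therefore
\[\|u_0\|_p^2\,F'(1)=\frac{2nN}m\int\big((m-1)P^2-(k+1)\gamma\big)u_0^2=-2nN\int e_Su_0^2 .\]
By \eqref{alg}--\eqref{ode}, $(f^ku_0^2e/\alpha)'=-f^ku_0^2(ne_S+xe)$, and $f^ku_0^2e/\alpha$ vanishes at both ends. So
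\[\|u_0\|_p^2\,F'(1)=2N\int xeu_0^2>0.\]
It follows that $\Qr_{c'}<\Qr_c$ for all $c'$ slightly smaller than $c$. By continuity, the minimum of $\Qr_c$ on any compact subinterval of $(0,1)$ is attained only at the left endpoint. Continuity at $0$ and $1$ completes the proof.
\end{proof}

\section{Estimates for the radial Ricci curvature}\label{sec_est}

For a function $A(r)$ define $T$ by $kT=NwA-\dot A$. By \eqref{ode0}, the expression $k\big(\dot T+(k+1+w)T-mwA\big)$ equals
\[\cP A:=w\big((2l+Ns)A+(N-1)\dot A\big)+\frac{Nt}{\alpha^2}A-\ddot A-(k+1)\dot A .\]
Thus $\cP e=wK$. By Lemma~\ref{maxpr}, a bounded $A$ with $\cP A\ge0$ is nonnegative.

\begin{lemma}\label{upper}
Let $\beta\ge0$ satisfy $(N-\beta)(2l+\beta)\ge2\beta(k+3)$. Then $K/e\ge2l+\beta s$. In particular, $K/e\ge2l$.
\end{lemma}

\begin{proof}
Let $\bar e=K/(2l+\beta s)$ and $v=\beta s/(2l+\beta s)\in[0,1)$. Then $\dot{\bar e}=2xv\bar e$. Since $x\le w$,
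\[\ddot{\bar e}+(k+1)\dot{\bar e}=2xv\bar e\,\big(k+3-4x(1-v)\big)\le2(k+3)wv\bar e .\]
Using $t\ge0$ we obtain
\begin{align*}
\cP(\bar e-e)&\ge w\bar e\,\big((N-\beta)s+2(N-1)xv-2(k+3)v\big)\\
&=\frac{w\bar es}{2l+\beta s}\big((N-\beta)(2l+\beta)-2\beta(k+3)+\beta x(N-2+\beta)\big)\ge0 .\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{deriv}
We have $\dot e\le xe$. In particular, $kt\ge(N-1)we$.
\end{lemma}

\begin{proof}
Put $\Xi=\dot e-xe$, $R=Ne/(k\alpha^2)$ and $\iota=z/w=y/(y+c^2)\in(0,1]$. Then $x=(1-\iota)w$ and $Nte/\alpha^2=R(Nwe-\dot e)$. The equation $\cP e=wK$ becomes
\begin{gather}
\dot\Xi=\big((N-1)w-k-1-R-x\big)\Xi+we\,G,\label{Xi}\\
G:=3(l-1)+(N-1)R+\iota(k+3-x+R)-K/e .\nonumber
\end{gather}

We first show that $\dot G>0$ at every $r>0$ with $\Xi\ge0$ and $G=0$. At such a point $\dot R\ge(x+2s)R$, and the dot derivative of $-K/e$ is at least $xK/e$. Also $\dot\iota\ge-\iota x$, because $\dot y\ge-wy$. Using $G=0$ to eliminate $K/e$ we get
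\[\dot G\ge2s\big((N-1+\iota)R-\iota x\big)+3(l-1)x .\]
The right-hand side is positive unless $l=1$ and $(k+\iota)R\le\iota x$.

Assume that we are in this remaining case. Then $G=0$ gives $K/e\le(k+3)\iota$, so $(k+3)\iota\ge2$ by Lemma~\ref{upper}. From \eqref{alg} and $t\geq0$ we get $2ky\le(k+3)((k+2)\iota+k)e$. Since $R=\frac{(k+1)e}{ky}\iota w$, the inequality $(k+\iota)R\le\iota x$ now yields
\[2(k+1)(k+\iota)\le(1-\iota)(k+3)\big((k+2)\iota+k\big).\]
This says $k(k-1)-4\iota+(k+2)(k+3)\iota^2\le0$, which contradicts $(k+3)\iota\ge2$.

Now suppose that $\Xi>0$ on a maximal interval $(r_0,r_1)$. Then $\Xi(r_0)=0$, also if $r_0=0$. Let $I>0$ be an integrating factor for \eqref{Xi}, so that $(I\Xi)'$ has the sign of $G$. It behaves like $r^{k+1}$ at $r=0$. Hence $G$ is positive somewhere in the interval. By the first step $G$ stays positive from there up to $r_1$. Thus $I\Xi$ keeps increasing, $r_1=\infty$, and $e/f'$ is increasing on $(r_0,\infty)$.

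For $c>0$ this contradicts the boundedness of $e$. For $c=0$ it implies that $e'=NPe-kt/r$ has a positive limit, which is again a contradiction.
\end{proof}

\section{An Obata type identity}\label{sec_obata}

We set
\[\eta=\frac{Ne}{n\kappa\alpha^2},\qquad\text{so that}\qquad\frac{\dot\eta}{\eta}=\frac{\dot e}e+2s .\]

\begin{proposition}\label{crit}
Let $\chi\ge1$ and $\delta$ be smooth functions of $r>0$ such that $\chi$ and $h:=\kappa\alpha(\eta-\delta)$ are bounded. Assume that for every $r>0$ the quadratic form
\begin{equation}\tag{A}\label{A}
\cQ(Y,Z)=(\chi Y-Z)\big((1+\eta)Y-Z\big)+\delta YZ-\frac1{4n\kappa}\big(\dot\chi Y+(1-\kappa)(\chi-1)Z\big)^2
\end{equation}
is positive definite, and that
\begin{equation}\tag{B}\label{B}
\eta z-\dot\delta-\big(k-s-(N-1)w\big)\delta-\frac1{8\kappa}\big(\kappa(\eta-\delta)-(\chi-1)w\big)^2\ge0 .
\end{equation}
Then $u_0$ is the only solution.
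\end{proposition}

\begin{proof}
Let $u,\phi,\psi$ be as in Lemma~\ref{decay}. Write $\nabla\psi=\xi\partial_r+\zeta$ with $\zeta$ tangent to $\mS^n$. Set
\[\Omega=\phi^{1-N}\phi_0,\qquad H=\phi^{-1}\nabla^2\phi-\phi_0^{-1}\nabla^2\phi_0 .\]
The trace-free part of $H$ is $\mathring H=E-E_0$.

We name the components as follows. Let $X=\mathring H(\partial_r,\partial_r)$. On $T\mS^k$ the tensor $H$ is $Y:=\alpha\xi$ times the metric. Its restriction to $T\mS^n$ is $H_S=Z\sigma^n+\mathring H_S$, with $\mathring H_S$ trace-free. Let $W$ be the $T\mS^n$-component of $H(\partial_r,\cdot)$. Then
\begin{gather*}
W=\partial_r\zeta+(\xi+P)\zeta,\qquad nZ=\Div\zeta+|\zeta|^2,\\
|\mathring H|^2=\tfrac m{m-1}X^2+n\kappa(Y-Z)^2+2|W|^2+|\mathring H_S|^2,\\
\langle\mathring H,H_S\rangle=|\mathring H_S|^2-(1-\kappa)XZ-n\kappa(Y-Z)Z .
\end{gather*}

\emph{The first divergence.} Consider
\[V=\phi\phi_0(\chi\xi\partial_r+\zeta)=\chi\,(\phi_0\nabla\phi-\phi\nabla\phi_0)-(\chi-1)\phi_0\nabla^{\mS^n}\phi .\]
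Up to a skew-symmetric tensor,
\[(\phi\phi_0)^{-1}\nabla V=\chi H+\dot\chi Y\,dr^2-(\chi-1)\big(H_S+dr\otimes(W+P\zeta)\big).\]
Let $J_1=\phi^{-N}\mathring H(V,\cdot)$. Applying \eqref{bianchi} to both $u$ and $u_0$ gives $\Div J_1=\phi^{-N}\big(\langle\mathring H,\nabla V\rangle+NE_0(\nabla\psi,V)\big)$. Written out, this is
\begin{align*}
\Omega^{-1}\Div J_1={}&\tfrac{m\chi}{m-1}X^2+X\big(\dot\chi Y+(1-\kappa)(\chi-1)Z\big)+n\kappa(Y-Z)(\chi Y-Z)+n\kappa\chi\eta Y^2\\
&+|\mathring H_S|^2+(1+\chi)|W|^2-(\chi-1)P\langle W,\zeta\rangle+Ne_S|\zeta|^2 .
\end{align*}

\emph{The second divergence.} Let $J_2=\Omega h\,(|\zeta|^2\partial_r-\xi\zeta)$. This field is orthogonal to $\nabla\psi$, and $\Omega=\exp((1-N)\psi)\phi_0^{2-N}$. Using $\nabla^{\mS^n}\xi=\partial_r\zeta$ we get
\[\Omega^{-1}\Div J_2=\big(h'+(k\alpha-(N-1)P)h\big)|\zeta|^2+h\langle W,\zeta\rangle-n\kappa(\eta-\delta)YZ .\]
By \eqref{alg}--\eqref{ode},
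\[Ne_S+h'+(k\alpha-(N-1)P)h=\kappa\alpha^2\big(\eta z-\dot\delta-(k-s-(N-1)w)\delta\big).\]

\emph{Conclusion.} Add the two identities and complete the squares in $X$ and in $W$, using $\chi\ge1$. By \eqref{B} the remaining coefficient of $|\zeta|^2$ is nonnegative. Hence
\[\Div(J_1+J_2)\ge n\kappa\,\Omega\,\cQ(Y,Z).\]
The field $J_1+J_2$ is bounded near $r=0$, so its flux through $\{r=r_1\}$ tends to zero as $r_1\to0$. By Lemma~\ref{decay}, both $\nabla\psi$ and $H$ are $O(\exp(-\nu r))$. For $r_1\to\infty$ the absolute value of the flux is therefore at most
\[\exp\big((ck-(N-2)P_\infty-2\nu+o(1))r_1\big)=\exp\big((2P_\infty-\mu-2\nu+o(1))r_1\big)\longrightarrow0 .\]
So $\cQ(Y,Z)$ vanishes identically, and $\psi$ does not depend on $r$. Since $\nabla\psi\to0$ at infinity, $\psi$ is constant. The equation $Lu=u^{p-1}$ then forces $u=u_0$.
\end{proof}

\section{Symmetry of minimizers}\label{sec_sym}

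\subsection{Existence}

\begin{lemma}\label{exist}
For all $1\le k\le m-3$ and $0\le c<1$, the constant $Q^*(\mM_c^{m,k})$ is attained by a solution.
\end{lemma}

\begin{proof}
This is the usual concentration argument. Proposition~\ref{mono} gives $Q:=Q^*(\mM_c^{m,k})\le\Qr_c<Q^*(\mS^m)$, and $Q>0$ by coercivity. By rearrangement \cite[Lem.~2.1]{ADHlow} there is an invariant minimizing sequence $u_j\ge0$ with $\|u_j\|_p=1$. We may assume $u_j\rightharpoonup u$ in $H^1$, and we put $v_j=u_j-u$.

The exponent $p$ is subcritical in dimension $n+1$, and $f^k\to\infty$. Hence the invariant functions in $H^1$ embed compactly into $L^p(\{r\ge1\})$. A cut-off, the positivity of $\cE$ and Aubin's sharp Sobolev inequality on $\{r\le2\}$ then give $\cE(v_j)\ge Q^*(\mS^m)\|v_j\|_p^2-o(1)$. With $\lambda=\|u\|_p^p$, the Brezis--Lieb lemma yields
\[Q\ge Q\lambda^{2/p}+Q^*(\mS^m)(1-\lambda)^{2/p}.\]
So $\lambda=1$ and $u$ is a minimizer. It is smooth and positive by elliptic regularity and the maximum principle, and a multiple of it is a solution.
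\end{proof}

\subsection{The case \texorpdfstring{$k\le3$}{k at most 3}}
For any $k$ we may choose
\begin{equation}\label{basic}
\chi=1,\qquad\delta=\delta_0:=\frac{\eta^2}{4+\eta}.
\end{equation}
Then $h$ is bounded. The form in \eqref{A} becomes
\begin{equation}\label{Q0}
\cQ_0=U^2+\frac{\eta^3}{(4+\eta)^2}Y^2,\qquad U:=Z-\Big(1+\frac{2\eta}{4+\eta}\Big)Y,
\end{equation}
which is positive definite. The left-hand side of \eqref{B}, divided by $\delta_0$, equals
\[\frac{4z}\eta+\frac{kt}e-k-1-\frac4{4+\eta}\Big(\frac{\dot e}e+2s+\frac\kappa2\Big).\]
By Lemma~\ref{deriv}, condition \eqref{B} therefore holds wherever
\begin{equation}\label{B1}
\frac{4z}\eta+\frac{kt}e\ge k+3-x+\frac\kappa2 .
\end{equation}

\begin{lemma}\label{small}
If $k\le3$, then \eqref{B1} holds for all $r>0$.
\end{lemma}

\begin{proof}
By \eqref{alg} we have $Nz/\eta=K/e+m\kappa-kt/e$. So \eqref{B1} is equivalent to
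\begin{equation}\label{B2}
\frac{4K}e+(N-4)\frac{kt}e\ \ge\ l(k+3)+k\Big(k-\frac12\Big)-\frac92\kappa-Nx .
\end{equation}

Let $N\ge4$, so that the left side is at least $4K/e\ge8l$. For $k\le2$ the right side is at most $5l+3\le8l$. For $k=3$ it equals
\[6l+\frac{15}2-\frac{27}{2(l+4)}-Nx\le8l+\frac{14}5-4x .\]
Here Lemma~\ref{upper} applies with $\beta=0.7$, since $3.3\cdot2.7\ge8.4$. It gives $4K/e\ge8l+\frac{14}5(1-x)$, as required.

Let $N\le3$. By Lemma~\ref{pos}, the left side of \eqref{B2} is at least $NK/e-(4-N)(k-l)$. Lemma~\ref{upper} then settles the three remaining cases:
\[\begin{array}{c|c|c|c}
(k,l)&\beta&\text{left side at least}&\text{right side}\\ \hline
(1,1)&0&4&3-2x\\
(1,2)&0&13&7.375-3x\\
(2,1)&0.5&6.5-1.5x&5.75-3x
\end{array}\]
\end{proof}

\subsection{The case of large \texorpdfstring{$m$}{m}}
For large $k$ the choice \eqref{basic} has to be modified near $r=0$.

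\begin{lemma}\label{large}
Fix $k\ge1$. For all sufficiently large $m$, the hypotheses of Proposition~\ref{crit} can be satisfied for every $c\in[0,1)$.
\end{lemma}

\begin{proof}
Put $\rho=\sqrt N\,r$. All limits and error terms below refer to $m\to\infty$. They are uniform in $c$ and in $\rho$ on bounded intervals.

\emph{Step 1: the limit of the radial solution.} We have $K\le k$, $n\kappa\to k$ and $e\le K/(2l)$. By \eqref{alg}, $y$ is bounded, so $w=O(r^2)$. Integrating the second equation in \eqref{ode} gives $t=O(Kr^2)$. Now \eqref{alg} shows that $n\kappa y/K\to1$ and $y+c^2\to1$. Hence $Nw\to\rho^2$.

By \eqref{ode}, the functions $Ne/K$ and $Nt/K$ of $\rho$ are locally bounded in $C^1$. Any subsequential limit $(\hat e,\hat t)$ satisfies $0\le\hat e\le\frac12$ and
\[\rho\hat e'=\rho^2\hat e-k\hat t,\qquad\rho\hat t'=-(k+1)\hat t+\rho^2(\hat e+1/k).\]
So $A=\hat e-\frac13$ is a bounded solution of $A''+(\frac{k+2}\rho-\rho)A'=3A$ on $(0,\infty)$. Being bounded, it is regular at $0$. If $A(0)>0$, then $\rho^{k+2}\exp(-\rho^2/2)A'$ is positive and increasing, and $A$ is unbounded. The same argument applies to $-A$, so $A=0$ and $k\hat t=\rho^2/3$. We conclude that
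\begin{equation}\label{limits}
\dot e/e\to0,\qquad\dot\eta/\eta\to2,\qquad z/\eta\to3,\qquad\eta\to0 .
\end{equation}

\emph{Step 2: the choice of $\chi$ and $\delta$.} Fix $\rho_1$ with $\rho_1^2>k+4$ and a smooth nonincreasing function $\varpi(\rho)$ such that
\[\varpi=1\ \text{ for }\rho^2\le k+3,\qquad\varpi=0\ \text{ for }\rho\ge\rho_1,\qquad|\rho\varpi'|\le\tfrac1{10}.\]
This is possible if $\rho_1$ is large. Set
\[\vartheta=\frac k{k+10}\varpi^2,\qquad\chi=1+\vartheta\eta,\qquad\delta=(1-\vartheta)\delta_0 .\]
Then $\chi$ and $h$ are bounded. Since $\alpha^{-1}\le r$, we have $\dot\vartheta\le0$ and $\dot\vartheta^2\le\vartheta/25$.

For $\rho\ge\rho_1$ this is the choice \eqref{basic}. By \eqref{ode0} we have $\dot w\ge w(1-w)$, so $w\ge\min\{1,w|_{\rho=\rho_1}\}$ there. For large $m$, Lemma~\ref{deriv} gives $kt/e\ge(N-1)w\ge k+4$, and \eqref{B1} holds.

\emph{Step 3: the region $\rho\le\rho_1$.} The square term in \eqref{B} is $O(\delta_0/m)$. By \eqref{limits}, the left-hand side of \eqref{B} divided by $\delta_0$ equals
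\[12-(1-\vartheta)(k+3-\rho^2)+\dot\vartheta+o(1)\ \ge\ 12-10-\tfrac15+o(1),\]
which is positive for large $m$.

To check \eqref{A}, use the variables $Y_1=\eta Y$ and $U$ from \eqref{Q0}. By \eqref{limits},
\[\cQ=\cQ_0-\vartheta Y_1U+\Big(\frac\vartheta4-\frac{(3\vartheta+\dot\vartheta)^2}{4k}\Big)Y_1^2+o(1)\,\vartheta\,(Y_1^2+U^2).\]
We have $\cQ_0\ge U^2$ and $(3\vartheta+\dot\vartheta)^2\le9\vartheta^2+\vartheta/25$. Therefore
\[\cQ\ge\Big(U-\frac\vartheta2Y_1\Big)^2+\frac\vartheta4\Big(\frac1{k+10}-\frac1{25k}\Big)Y_1^2-o(1)\,\vartheta\,(Y_1^2+U^2).\]
For large $m$ this is positive definite wherever $\vartheta>0$. Where $\vartheta=0$ we have $\cQ=\cQ_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $k\ge4$ choose $m_0(k)\ge k+4$ according to Lemma~\ref{large}. Let $m\ge m_0(k)$ and $c<1$. By Lemma~\ref{small} or Lemma~\ref{large}, Proposition~\ref{crit} applies. So the minimizer from Lemma~\ref{exist} is $u_0$, and $Q^*(\mM_c^{m,k})=\Qr_c$. For $c=1$ both sides equal $Q^*(\mS^m)$. Proposition~\ref{mono}, formula \eqref{GN} and Theorem~\ref{known} give the remaining claims.
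\end{proof}

\section{Cut-off arguments}\label{sec_cut}

We use necks of the type constructed in \cite{ADH}. Instead of passing to limits of solutions, we localize the Yamabe functional by a partition of unity. This was done for product manifolds in \cite[proof of Thm.~1.1]{AFP}.

\begin{proof}[Proof of Theorem~\ref{thm_surg}]
The case $k=0$ is covered by Theorem~\ref{known} and \eqref{surg}, so let $k\ge1$. The minimizers of Lemma~\ref{exist} lie in $C^2\cap L^2\cap L^\infty$. Together with Theorem~\ref{known}(iii), this shows $\wLa_{m,k}\le\sLa_{m,k}$. Theorem~\ref{known}(i) then gives the first claim.

If $\sigma^*(M)\le0$, the second claim follows from \eqref{surg}. So let $g$ be a metric on $M$ with $Q^*(M,g)>0$. Extend it by the round metric to $\hat M=M\sqcup\mS^m$, which does not change $Q^*$. Remove from $\hat M$ the surgery sphere and a great $k$-sphere in $\mS^m$. Gluing the two resulting ends gives $M'$.

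Let $\varrho$ be a smooth positive function on the complement of the two spheres that equals the distance to them nearby. Put $\hat g=\varrho^{-2}g$ and $\tau=-\log\varrho$. In Fermi coordinates, $\hat g$ differs on the $i$-th end from $d\tau^2+\exp(2\tau)h_i+\sigma^n$ by $O(\exp(-\tau))$ in $C^2$. Here $h_i$ is the metric induced on the $i$-th sphere.

Let $\ep>0$ be small and $T$ large, and fix a large length $b$. Keep $\hat g$ on $\{\tau\le T+b\}$, cut off the error beyond this set, and join the two ends slowly. We obtain a metric on $M'$. Outside the two pieces $\{\tau<T\}$ it is $\ep$-close in $C^2$ to a neck
\[d\tau^2+\exp(2F(\tau))h_\tau+\sigma^n,\qquad F\ge T,\quad|F'|\le1,\quad|F''|\le\ep .\]
Here $\tau$ now runs through the whole neck. The metric $h_\tau$ is a convex combination of $h_1$ and $h_2$ whose coefficients have first and second derivatives bounded by $\ep$.

Consider a subset of the neck of the form $\{|\tau-\tau_0|<b\}\times B\times\mS^n$, where $B$ is a ball of radius $b\exp(b)$ for the metric $\exp(2F(\tau_0))h_{\tau_0}$. As $\ep\to0$ and $T\to\infty$ with $b$ fixed, these sets become uniformly $C^2$-close to subsets of $\mM_c^{m,k}$ with $c=|F'(\tau_0)|$. On the model spaces $\cE$ controls the $H^1$-norm uniformly. So we can choose $\ep$ and $T$ such that every $v$ supported in such a set satisfies
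\begin{equation}\label{local}
\cE(v)\ge(1-b^{-1})\min\{Q^*(M,g),\sLa_{m,k}\}\,\|v\|_p^2,\qquad\|v\|_2^2\le C\cE(v).
\end{equation}
Here and below, $C$ does not depend on $b$.

Both estimates also hold for $v$ supported in the unchanged part $\{\tau<T+b\}$. The first follows from conformal invariance. After the conformal change back to $g$, the second reads $\int_{\hat M}\varrho^{-2}v^2\le C\cE(v)$. This follows from Hardy's inequality in codimension $m-k\ge3$ and from $Q^*(\hat M,g)>0$.

The unchanged part and finitely many of the sets above cover $M'$. We can choose a subordinate family $\chi_j$ with $\sum\chi_j^2=1$ and $\sum|d\chi_j|^2\le Cb^{-2}$, by partitioning first in $\tau$ and then in $S^k$. For $u\in C^\infty(M')$, the second estimate in \eqref{local} gives
\[\cE(u)=\sum_j\cE(\chi_ju)-a\int u^2\sum_j|d\chi_j|^2\ge(1-Cb^{-2})\sum_j\cE(\chi_ju).\]
Moreover, $\|u\|_p^2=\|\sum\chi_j^2u^2\|_{p/2}\le\sum\|\chi_ju\|_p^2$. The first estimate in \eqref{local} now yields
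\[\sigma^*(M')\ge(1-Cb^{-1})\min\{Q^*(M,g),\sLa_{m,k}\}.\]
Let $b\to\infty$ and take the supremum over $g$.
\end{proof}

\section{Explicit bounds for \texorpdfstring{$k\le m-3$}{k at most m-3}}\label{sec_bound}

Let $S_d=Q^*(\mS^d)/a_d=\frac{d(d-2)}4\omega_d^{2/d}$. The next lemma adapts the H\"older argument of \cite{ADHprod} to a one-dimensional factor.

\begin{lemma}\label{line}
Let $M$ be a Riemannian manifold of dimension $d=m-1\ge3$, let $V$ be a continuous function on $M$, and let $\Theta>0$. Suppose that
\[\int_M\big(|dv|^2+Vv^2\big)\ge\Theta^{1/d}S_d\|v\|^2_{2d/(d-2)}\]
for all compactly supported $v$. Then all compactly supported $u$ on $\mR\times M$ satisfy
\[\int_{\mR\times M}\big(|du|^2+Vu^2\big)\ge\big((1-N^{-2})^{m-1}\Theta\big)^{1/m}S_m\|u\|_p^2 .\]
\end{lemma}

\begin{proof}
Apply $Q^*(\mR\times\mS^d)=Q^*(\mS^m)$ to functions $v$ on $\mR$ and rescale. For all $\lambda>0$ this gives
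\[\|v'\|_2^2+\lambda\|v\|_2^2\ge C_d\lambda^{d/m}\|v\|_p^2,\qquad C_d=(4/N^2)^{d/m}\omega_d^{-2/m}S_m .\]
By optimizing $\lambda$, this family of inequalities is equivalent to a single one of the form $\int|v|^p\le C\|v'\|_2^{2/N}\|v\|_2^{2d/N}$.

Let $\bar u$ be the function on $M$ given by the $L^2$-norm of $u$ along $\mR$. Integrate the last inequality over $M$ and apply H\"older's inequality. The result is
\[\int|u|^p\le C\|\partial_\tau u\|_2^{2/N}\|\bar u\|_{2d/(d-2)}^{2d/N}\]
with the same $C$. Hence $\|\partial_\tau u\|_2^2+\lambda\|\bar u\|^2_{2d/(d-2)}\ge C_d\lambda^{d/m}\|u\|_p^2$ for all $\lambda>0$. Now use $|d\bar u|^2\le\int_\mR|d^Mu|^2$, apply the hypothesis to $\bar u$, and take $\lambda=\Theta^{1/d}S_d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_bound}]
Put $\Theta_{m,k}=(\sLa_{m,k}/Q^*(\mS^m))^m$, so that $\Theta_{m,0}=1$. For $k\ge1$ apply Lemma~\ref{line} to $M=\mR^{k-1}\times C_c$ with $V=\scal/a_{m-1}$ and $\Theta=\Theta_{m-1,k-1}$, see \eqref{cone}. Since $\scal\ge0$ and $a_m<a_{m-1}$, we get
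\[\Theta_{m,k}\ge(1-N^{-2})^{m-1}\Theta_{m-1,k-1}.\]

If $k\le3$, then by Theorem~\ref{main} only $c=0$ and functions on $\mR^{k+1}$ matter. For such functions, scaling shows that the best constant for a constant potential $V>0$ is proportional to $V^{n/m}$. Passing from $V=nl/a_{m-1}$ to $V=nl/a_m$ multiplies $V$ by $(1-N^{-2})^{-1}$. So the exponent $m-1$ improves to $m-1-n=k$. Induction on $k$ with $l$ fixed proves the first inequality of the theorem.

For fixed $m$, the exponent of each factor $1-i^{-2}$ is largest when $l=1$. Write the product in that case as $\exp(-\Sigma_m/m)$. For $m=4,\dots,9$ the numbers $\Sigma_m$ are smaller than
\[0.288,\quad0.524,\quad0.717,\quad0.962,\quad1.160,\quad1.324,\]
respectively. For $m\ge6$ we have $\Sigma_{m+1}-\Sigma_m=-m\log(1-(m-1)^{-2})\le1/(m-2)$. It follows that $\Sigma_m<0.15\,m$ and $\Sigma_m<\log m$ for all $m$. Finally, $\exp(-0.15)>0.86$.
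\end{proof}

\section{The spinorial threshold for \texorpdfstring{$k=m-2$}{k=m-2}}\label{sec_spin}

\begin{proof}[Proof of Theorem~\ref{thm_spin}]
By Theorem~\ref{known}(i) and conformal invariance, it suffices to bound $Q^*_{\rm spin}$ of the flat manifold $F=\mR^{m-2}\times C_c$ for $c\in[0,1]$. The metric of $C_c$ is $d\varrho^2+c^2\varrho^2d\theta^2$ if $c>0$ and $d\varrho^2+d\theta^2$ if $c=0$.

The Dirac operator of $C_c$ is essentially self-adjoint. For $c=0$ this follows from completeness. For $c>0$ it follows from Chou's criterion \cite{Chou}, which requires that the Dirac operator of the link has no eigenvalue in $(-\frac12,\frac12)$. Here these eigenvalues lie in $c^{-1}(\mathbb Z+\frac12)$. The Fourier transform on $\mR^{m-2}$ decomposes the Dirac operator $D$ of $F$ into bounded symmetric perturbations of that of $C_c$. So $D$ is essentially self-adjoint as well.

For compactly supported $\varphi$ we have $\|D\varphi\|_2=\|\nabla\varphi\|_2$. The spinor bundle is a sum of flat line bundles with holonomy $-\exp(\pm i\pi c)$. In a parallel frame on the universal covering, the components of $\varphi$ thus have $\theta$-frequencies in $\mathbb Z\pm\frac{1-c}2$.

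We construct a linear map that sends $\varphi$ to a finite family of functions $J_i\varphi$ on $\mR^m$ with
\begin{equation}\label{J}
\sum_i\|J_i\varphi\|_2^2=\|\varphi\|_2^2,\qquad\sum_i\|dJ_i\varphi\|_2^2\le\|D\varphi\|_2^2,\qquad\sum_i\|J_i\varphi\|_q^2\ge5^{-\frac1{2m}}\|\varphi\|_q^2 .
\end{equation}
In both cases below we stretch the angular direction by a factor $b\le\sqrt5$ and multiply the functions by $b^{-1/2}$. This preserves $L^2$-norms and multiplies squared $L^q$-norms by $b^{-1/m}$. The first property is then clear, and the third follows from the triangle inequality in $L^{q/2}$.

\emph{Let $c\ge1/\sqrt5$.} Multiply each component by $\exp(\mp i\frac{1-c}2\theta)$, so that it becomes periodic. Read $(\varrho,\theta)$ as polar coordinates on $\mR^2$, which means $b=1/c$. The gradient estimate follows from $|j|\le c^{-1}|j\pm\frac{1-c}2|$ for $j\in\mathbb Z$.

\emph{Let $c<1/\sqrt5$.} Take the components of $\sin(\theta/2)\varphi$ on $0<\theta<2\pi$ and those of $\cos(\theta/2)\varphi$ on $-\pi<\theta<\pi$. After stretching by $b=\sqrt5$, each of the two domains is the product of $\mR^{m-2}$ with a planar sector or strip. Extend the functions by zero. All frequencies of $\varphi$ have modulus at least $\frac14$, so on each circle
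\[\frac15\int\Big(|\nabla_{\partial_\theta}\varphi|^2+\frac14|\varphi|^2\Big)d\theta\le\int|\nabla_{\partial_\theta}\varphi|^2d\theta .\]
This gives the gradient estimate, and \eqref{J} is proved. It extends to the domain of the closure of $D$.

Interpolating between the first two properties in \eqref{J} (the Heinz inequality) gives $\sum_i\|\Delta^{1/4}J_i\varphi\|_2^2\le\||D|^{1/2}\varphi\|_2^2$. On $\mR^m$ one has the sharp inequality $\|\Delta^{1/4}v\|_2^2\ge\frac{m-1}2\omega_m^{1/m}\|v\|_q^2$, see \cite[Thm.~8.4]{LL}. Hence
\[\||D|^{1/2}\varphi\|_2^2\ge\lambda\|\varphi\|_q^2,\qquad\lambda:=5^{-\frac1{2m}}\,\frac{m-1}2\,\omega_m^{1/m}.\]
For compactly supported $\varphi$, apply this to $\varphi_1=\operatorname{sign}(D)\varphi$. We get
\[\||D|^{1/2}\varphi\|_2^2=(D\varphi,\varphi_1)\le\lambda^{-1/2}\|D\varphi\|_{q^*}\||D|^{1/2}\varphi\|_2 .\]
Thus $(D\varphi,\varphi)\le\||D|^{1/2}\varphi\|_2^2\le\lambda^{-1}\|D\varphi\|_{q^*}^2$. This means $Q^*_{\rm spin}(F)\ge4\frac{m-1}m\lambda^2$, which is the claimed bound.
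\end{proof}

\section{Bordism arguments}

\begin{proof}[Proof of Corollary~\ref{cor}]
The manifold $S^2\times S^2$ arises from $S^4$ by a one-dimensional surgery. So \eqref{surg} and Theorems~\ref{main} and~\ref{thm_bound} give $\sigma^*(S^2\times S^2)\ge(3/4)^{1/4}Q^*(\mS^4)>57.2$. LeBrun \cite{Le} proved that $\sigma^*(\CP^2)=12\sqrt2\,\pi<53.4$. This shows (i).

A manifold as in (ii) arises from $S^m$ by surgeries of codimension at least three \cite{GL}. So Theorems~\ref{thm_surg} and~\ref{thm_bound} apply. The spin bordism groups vanish in dimensions $5$, $6$ and $7$.

For $m=6$ the same argument gives
\[\sigma^*(\CP^3)\ge\Big(\frac34\Big(\frac89\Big)^2\Big(\frac{15}{16}\Big)^3\Big)^{1/6}Q^*(\mS^6)>85.4 .\]
The Fubini--Study metric with scalar curvature $48$ has volume $\pi^3/6$. Its Yamabe constant is therefore at most $48\pi\,6^{-1/3}<83$.
\end{proof}

\end{document}
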